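\documentclass[reqno,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}\newcommand{\PP}{\mathbb P}\newcommand{\TT}{\mathbb T}
\newcommand{\x}{\mathbf x}\newcommand{\y}{\mathbf y}\newcommand{\z}{\mathbf z}
\newcommand{\m}{\mathbf m}\newcommand{\n}{\mathbf n}\newcommand{\0}{\mathbf 0}
\newcommand{\1}{\mathbf 1}\newcommand{\ba}{\mathbf a}\newcommand{\bc}{\mathbf c}
\newcommand{\br}{\mathbf r}\newcommand{\bs}{\mathbf s}\newcommand{\bt}{\mathbf t}
\newcommand{\bu}{\mathbf u}\newcommand{\bv}{\mathbf v}\newcommand{\bw}{\mathbf w}
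\newcommand{\bl}{\boldsymbol\ell}\newcommand{\bQ}{\mathbf Q}\newcommand{\bL}{\mathbf L}
\newcommand{\ve}{\varepsilon}\newcommand{\fS}{\mathfrak S}\newcommand{\cZ}{\mathcal Z}
\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\cof}{cof}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\meas}{meas}\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\End}{End}

\title[Cubic fourfolds with a double plane]{Cubic fourfolds with a double plane:\\ a secondary term and a power saving}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11D45 (11D25, 11G35, 11H06, 22E40)}

\begin{document}

\begin{abstract}
We count rational points on the cubic fourfold $x_1Q_1(\y)+x_2Q_2(\y)+x_3Q_3(\y)=C(\y)$, for any net of conics without base points and any cubic form $C$. The asymptotic formula has a secondary term and a power saving.
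\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Up to logarithms, a cubic form in six variables is expected to have $B^3$ integer zeros in a box of side $B$. This is only the square root of the number of points in the box, and asymptotic formulae are correspondingly scarce. Given such a form $F$ and a compactly supported weight $W:\RR^6\to\RR$, put
\[
N(B)=\sum_{\substack{\x,\y\in\ZZ^3\\F(\x,\y)=0}}W\Big(\frac{\x}{B},\frac{\y}{B}\Big),\qquad
\sigma_\infty=\lim_{\epsilon\to0}\frac1{2\epsilon}\int_{|F|\le\epsilon}W(\x,\y)\,d\x\,d\y .
\]
Browning, Munshi and Wang \cite[Thm.~1.1]{BMW} have recently applied the circle method to $F=x_1y_1^2+x_2y_2^2+x_3y_3^2$. For smooth $W\ge0$ supported away from $y_1y_2y_3=0$, they prove that
\begin{equation}\label{eq:BMW}
N(B)=\frac{\sigma_\infty}{\zeta(3)}B^3\log B+O\big(B^3(\log B)^\ve\big).
\end{equation}

We shall find the term of order $B^3$, save a power of $B$ in the error, and remove the condition on the support of $W$. We do so for all forms
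\begin{equation}\label{eq:F}
F(\x,\y)=x_1Q_1(\y)+x_2Q_2(\y)+x_3Q_3(\y)-C(\y),
\end{equation}
where $C\in\ZZ[\y]$ is an arbitrary ternary cubic form, possibly zero, and $\bQ=(Q_1,Q_2,Q_3)$ is a triple of integral quadratic forms with no common zero in $\PP^2(\CC)$. A general cubic fourfold that is singular along a rational plane has such an equation; this is the first of the families listed in the introduction of \cite{BMW}. Define
\[
\fS=\lim_{T\to\infty}\frac{3}{4\pi T^3}\sum_{\substack{\bt\in\ZZ^3\text{ primitive}\\|\bt|\le T}}\gcd\big(Q_1(\bt),Q_2(\bt),Q_3(\bt),C(\bt)\big).
\]
The summand is periodic, and so $\fS$ is a positive rational multiple of $1/\zeta(3)$.

\begin{theorem}\label{t:main}
There is an absolute constant $\delta>0$ with the following property. Let $F$ be as in \eqref{eq:F}, where $Q_1,Q_2,Q_3$ have no common zero in $\PP^2(\CC)$, and let $W:\RR^6\to\RR$ be any compactly supported Lipschitz function. Then there is a constant $c(W)$ such that
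\[
N(B)=\fS\sigma_\infty B^3\log B+c(W)B^3+O_{F,W}(B^{3-\delta}).
\]
\end{theorem}

A formula for $c(W)$ is given in \eqref{eq:cW}. We also obtain the conjecture of Manin \cite{FMT}, in its strong form and without weights, for the fourfold $X\subset\PP^5$ defined by $F$.

\begin{corollary}\label{c:manin}
Let $\|\cdot\|$ be any norm on $\RR^6$. Put $H(z)=\|\z\|^3$ if $z\in\PP^5(\QQ)$ is represented by the primitive vector $\z\in\ZZ^6$. Then
\[
\#\{z\in X(\QQ):H(z)\le B\}=c_1B\log B+c_0B+O(B^{1-\delta/7}),
\]
where $c_0\in\RR$ and $c_1$ is the constant of Peyre \cite{Peyre} for the blow-up of $X$ along $\y=\0$.
\end{corollary}

\begin{example}
For the form in \eqref{eq:BMW} we have $\fS=1/\zeta(3)$. Here $c(W)$ contains separate contributions from the planes $\x=\0$ and $\y=\0$, and from each of the infinitely many planes
\[
x_k=a^2x_i+b^2x_j=by_i-ay_j=0,\qquad (a:b)\in\PP^1(\QQ),\quad\{i,j,k\}=\{1,2,3\}.
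\]
All of these are concealed by the error term in \eqref{eq:BMW}.
\end{example}

\begin{remark}
We do not treat nets with base points, and Theorem~\ref{t:main} would be false for some of them. Indeed, Blomer, Br\"udern and Salberger \cite{BBS} obtain the order $B^3(\log B)^4$ for $x_1y_2y_3+x_2y_1y_3+x_3y_1y_2$. Our exponent $\delta$ is very small and we have not computed it.
\end{remark}

We end with an outline of the proof, which does not use the $\delta$-method. Write $\y=h\bt$ with $\bt$ primitive, as in the heuristic discussion in \cite[\S9]{BMW}. Then $\x$ runs over a coset of a planar lattice of determinant about $|\bt|^2$, and the geometry of numbers suffices when $|\bt|\le B^{1-\eta}$. When $|\bt|$ has order $B$, however, each coset holds only $O(1)$ points on average. Ranges of this kind occur for other fibred varieties, as in work of Bonolis--Browning--Huang \cite{BBH} and Heath-Brown--Loughran \cite{HBL}, where an upper bound is enough to discard them. For us this range contributes to $c(W)$ and has to be evaluated.

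To this end we parametrise the solutions by rank $2$ sublattices of $\ZZ^6$, taken modulo a unipotent group attached to the net. This turns the count into an integral over a translate of a $3$-dimensional torus in a finite cover of $\Sp_6(\ZZ)\backslash\Sp_6(\RR)$. Qualitatively, such translates are governed by Ratner's theory, as in work of Shah \cite{Shah}, but we need a polynomial rate. Following a strategy familiar from Bourgain--Gamburd \cite{BG} and Lindenstrauss--Mohammadi--Wang \cite{LMW}, we first show that the measure is well spread out and then invoke a spectral gap. Since our torus is rational, the first step can be carried out modulo primes. Here we use an auxiliary polynomial, in the manner of Walsh's work \cite{Walsh} on the inverse sieve problem of Helfgott and Venkatesh \cite{HV}, together with a form of the escape from subvarieties of Eskin--Mozes--Oh \cite{EMO}. Avoidance of subvarieties is also combined with interpolation at many primes in \cite[\S28]{Equi}, in connection with Manin's conjecture for homogeneous spaces.

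\section{The Manin conjecture}

We deduce Corollary~\ref{c:manin} from Theorem~\ref{t:main}. Let $N_0(B)$ count the integer zeros of $F$ with $\|\z\|\le B$, and let $\sigma$ be the real density of the unit ball. For the Lipschitz weight $W(\z)=\max(0,1-\|\z\|)$ we have $\sigma_\infty=\sigma/4$ and
\[
\int_0^BN_0(b)\,db=BN(B)=\tfrac14\fS\sigma B^4\log B+c(W)B^4+O(B^{4-\delta}).
\]
As $N_0$ is increasing, differencing over intervals of length $B^{1-\delta/2}$ gives
\[
N_0(B)=\fS\sigma B^3\log B+c'B^3+O(B^{3-\delta/2}\log B)
\]
for some $c'$. M\"obius inversion now yields the stated formula, with $c_1=\fS\sigma/(6\zeta(3))$.

The blow-up $\widetilde X$ is the $\PP^2$-bundle over $\PP^2$ with equation $\x\cdot\bQ(\bt)=hC(\bt)$. It is a crepant resolution of $X$. Its Picard group and effective cone are generated by the exceptional divisor and the pull-back of a line, and $-K_{\widetilde X}$ is three times their sum. Exactly as in \cite[\S2]{BMW}, it follows that $\alpha(\widetilde X)=1/9$, $\beta(\widetilde X)=1$ and $\tau_\infty=3\sigma/2$. Next, $\fS=\prod_p\fS_p$, where $\fS_p$ is the integral of $\max(|\bQ(\bt)|_p,|C(\bt)|_p)^{-1}$ over primitive $\bt\in\ZZ_p^3$. On writing $\y=p^j\bt$, we find that the $p$-adic density of $F$ is
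\[
\sigma_p=\int_{\ZZ_p^3}\frac{\1_{|C(\y)|_p\le|\bQ(\y)|_p}}{|\bQ(\y)|_p}\,d\y=\frac{\fS_p}{1-p^{-1}}.
\]
The Tamagawa volume of $\widetilde X(\QQ_p)$ is $\sigma_p(1-p^{-3})/(1-p^{-1})$ and the convergence factor is $(1-p^{-1})^2$. Thus $\tau_p=(1-p^{-3})\fS_p$, and Peyre's constant is $\frac19\cdot\frac32\sigma\cdot\fS/\zeta(3)=c_1$.

\section{Enter the geometry of numbers}

\subsection*{Notation and basic facts}
Vectors are rows, $|\cdot|$ is the Euclidean norm, and from now on $\|\cdot\|$ is the operator norm. Implied constants may depend on $F$, $W$ and $\ve$, but \emph{every exponent written $O(1)$ is absolutely bounded}. We take $B$ to be large. Doubling $F$ does not change $\fS\sigma_\infty$, so we may assume that $Q_i(\y)=\y A_i\y^T$ for symmetric integer matrices $A_i$. We write $\cof A$ for the cofactor matrix of a $3\times3$ matrix $A$, so that $\ba A\times\bc A=(\ba\times\bc)\cof A$.

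Let $\kappa(n)$ be the square-free kernel of $n$. By Rankin's trick, $O(T^\ve)$ integers $n\le T$ have a given kernel. For primitive $\ba\in\ZZ^3$ we have the standard bound
\begin{equation}\label{eq:line}
\#\{\bt\in\ZZ^3\text{ primitive}:\ba\cdot\bt=0,\ |\bt|\le T\}\ll1+T^2/|\ba|.
\end{equation}
Let $\Lambda$ be a planar lattice with successive minima $\lambda\le\lambda'$. If $f$ is supported in a disc of radius $O(\rho)$ and has Lipschitz constant $O(1/\rho)$, then
\begin{equation}\label{eq:lattice}
\sum_{\x\in\x_0+\Lambda}f(\x)=\frac1{\det\Lambda}\int f+O\Big(1+\frac\rho\lambda\Big).
\end{equation}
For $\lambda'\le\rho$ this follows on tiling the plane by cells of diameter $O(\lambda')$. Otherwise both the sum and the main term are $O(1+\rho/\lambda)$.

\subsection*{The fibres}
Our hypothesis gives $|\bQ(\bt)|\asymp|\bt|^2$. By the Nullstellensatz there is a positive integer $N_1$ that is divisible by $q(\bt)=\gcd(\bQ(\bt))$ for all primitive $\bt$. For such $\bt$, the lattice
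\[
\Lambda(\bt)=\{\x\in\ZZ^3:\x\cdot\bQ(\bt)=0\}
\]
has determinant $|\bQ(\bt)|/q(\bt)\asymp|\bt|^2$. Let $\lambda(\bt)\ll|\bt|$ be its first minimum. For $h\ge1$ we put
\[
\nu(h,\bt)=\sum_{\substack{\x\in\ZZ^3\\\x\cdot\bQ(\bt)=hC(\bt)}}W\Big(\frac\x B,\frac{h\bt}B\Big),\qquad
\nu^*(h,\bt)=q(\bt)\1_{q(\bt)\mid hC(\bt)}\frac{B^2}{|\bt|^2}\,I\Big(\frac{h|\bt|}B,\frac\bt{|\bt|}\Big),
\]
where
\[
I(r,\bu)=\frac1{|\bQ(\bu)|}\int_{\x\cdot\bQ(\bu)=rC(\bu)}W(\x,r\bu)\,d\x\qquad(r\ge0,\ \bu\in S^2).
\]
The function $I$ is Lipschitz with compact support, and $\sigma_\infty=\int_{S^2}\int_0^\infty I\,dr\,d\bu$. Both $\nu$ and $\nu^*$ vanish unless $h|\bt|\ll B$, and \eqref{eq:lattice} yields
\begin{equation}\label{eq:nu}
\nu(h,\bt)=\nu^*(h,\bt)+O(B/\lambda(\bt)).
\end{equation}

\subsection*{Special planes}
Let $A(\bt)$ be the matrix with columns $A_i\bt^T$ and put $J(\bt)=\det A(\bt)$. Thus $\bQ(\bt)=\bt A(\bt)$ and $8J$ is the Jacobian of $\bQ$. The $Q_i$ form a regular sequence, so the ideal that they generate has dimension $9$ in degree $3$. It does not contain $J$, since the Grothendieck residue vanishes on the ideal but not on the Jacobian \cite[Ch.~5, \S\S1--2]{GH}. Hence
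\begin{equation}\label{eq:C}
C=\bL\cdot\bQ+\vartheta J,
\end{equation}
for some $\vartheta\in\QQ$ and a triple $\bL$ of rational linear forms. If $\vartheta=0$, we call the solutions with $\x=\bL(\y)$ \emph{trivial}. If $\vartheta\ne0$, no solution is trivial.

A primitive vector $\bl$, taken up to sign, is a \emph{special line} if $\bl\cdot\y$ divides $\x_{\bl}\cdot\bQ(\y)$ for some primitive $\x_{\bl}\in\ZZ^3$. On $\bl^\perp$ the $Q_i$ then span a pencil of binary quadratic forms with no common zero. So $\pm\x_{\bl}$ is unique, and every binary cubic lies in the ideal of the pencil. Thus $C=\bL_{\bl}\cdot\bQ$ on $\bl^\perp$, for rational linear forms $\bL_{\bl}$. By Cramer's rule, we may assume that $\x_{\bl}$ and the coefficients of $\bL_{\bl}$ have height $\ll|\bl|^{O(1)}$. The form $F$ vanishes on
\[
\Pi_{\bl}=\{(\bL_{\bl}(\y)+s\x_{\bl},\y):s\in\RR,\ \y\in\bl^\perp\}.
\]
The \emph{special planes} are the $\Pi_{\bl}$, the plane $\y=\0$ and, if $\vartheta=0$, the plane $\x=\bL(\y)$. For each of them we set $m(\Pi)=\det(\Pi\cap\ZZ^6)^{-1}\int_\Pi W$.

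\subsection*{Summary}
We work with parameters
\[
V=B^{\eta_1},\qquad Z=V^{\eta_2},\qquad Y=Z^{1/4},
\]
where $\eta_1,\eta_2>0$ are sufficiently small absolute constants. Let $\cS$ be the set of primitive $\bt$ such that $\bl\cdot\bt=0$ for a special line with $|\bl|\le V^4$. Put $\chi(\bu)=\min(1,\max(0,Y|\bu|-1))$, which is $0$ for $|\bu|\le1/Y$ and $1$ for $|\bu|\ge2/Y$. For $\z\in\RR^3$, define the shifted count
\[
\nu_\z(h,\bt)=\sum_{\substack{\x\cdot\bQ(\bt)=hC(\bt)\\(\x,h\bt)\text{ not trivial}}}W\Big(\frac\x B+\z\times\bQ\Big(\frac\bt B\Big),\frac{h\bt}B\Big).
\]
Then $N(B)=M(B)+E_1(B)+E_2(B)+E_3(B)$, where
\begin{align*}
M(B)&=\sum\nu^*,\qquad E_1(B)=\sum(1-\chi)(\nu-\nu^*),\qquad E_3(B)=\sum_{\bt\notin\cS}\chi\,(\nu_\0-\nu^*),\\
E_2(B)&=\sum_{\bt\in\cS}\chi\,(\nu-\nu^*)+\sum_{\bt\notin\cS}\chi\,(\nu-\nu_\0)+\sum_{\x\in\ZZ^3}W(\x/B,\0).
\end{align*}
Here $\chi=\chi(\bt/B)$, and all sums but the last are over $h\ge1$ and primitive $\bt$. Theorem~\ref{t:main} follows from Propositions~\ref{p:M}, \ref{p:E12} and~\ref{p:E3}, with
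\begin{equation}\label{eq:cW}
c(W)=b^*+\sum_{\Pi\text{ special}}m(\Pi)
\end{equation}
and $b^*$ given by \eqref{eq:bstar}.

\section{Nets of conics}

\subsection*{The apolar net}
For a $3\times3$ matrix $\Theta$, put $\xi(\Theta)=(\tr(A_i\Theta))_{1\le i\le3}$. Let $U$ be the $3$-dimensional space of real symmetric matrices $\alpha$ with $\xi(\alpha)=\0$. Write $U_\ZZ$ for its integer points and $U_\CC$ for its complexification. Since $\xi(\y^T\y)=\bQ(\y)$, our hypothesis says that \emph{$U_\CC$ contains no matrix of rank one}.

\begin{lemma}\label{l:net}
\begin{enumerate}
\item[(i)] The matrices $\cof\alpha$, for $\alpha\in U$, span the space of symmetric matrices. The determinant does not vanish identically on $U$.
\item[(ii)] For non-zero $\ba\in\RR^3$ we have $\dim\ba U\ge2$, with equality only at the zeros of a non-zero cubic form.
\item[(iii)] There is a non-zero integral form $\cR$ such that, for any primitive $\bt$, any prime $p$ and any linear map $f:U_\ZZ\to\ZZ^3$, the congruence $\bt\cof\alpha\equiv f(\alpha)\bmod p$ has $O(p\gcd(p,\cR(\bt)))$ solutions $\alpha\in U_\ZZ/pU_\ZZ$.
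\end{enumerate}
\end{lemma}

\begin{proof}
(i): Suppose that $S$ is symmetric and that $\tr(S\cof\alpha)$ vanishes on $U$. Then $\tr(S\cof\Theta)=\sum_i\xi_i(\Theta)l_i(\Theta)$ for all symmetric $\Theta$, with linear forms $l_i$. Taking $\Theta=\y^T\y$ gives $\sum_iQ_i(\y)l_i(\y^T\y)=0$. A regular sequence has only Koszul syzygies, so $l_i=\sum_jc_{ij}\xi_j$ with $c_{ij}=-c_{ji}$. Hence $\tr(S\cof\Theta)$ is identically zero and $S=0$. If the determinant vanished on $U$, then so would its derivative $\tr(S\cof\alpha)$ in any direction $S\in U$, which we have just ruled out.

(ii): The complex symmetric matrices annihilated by $\ba$ form a projective plane, in which those of rank one form a conic. So this plane contains no line of $\PP(U_\CC)$, whence $\dim\ba U\ge2$. The singular members of $\PP(U_\CC)$ form a curve and have rank two, so their kernels do not cover $\PP^2$. Thus the determinant of $\alpha\mapsto\ba\alpha$ is a non-zero cubic form in $\ba$.

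(iii): Fix a basis $\alpha_1,\alpha_2,\alpha_3$ of $U_\ZZ$ with $\det\alpha_1\ne0$, and write $\alpha=\sum s_i\alpha_i$. The pencil $s_3=0$ has at most three singular members, and their cofactor matrices are non-zero. For a general $\bt_0\in\ZZ^3$, therefore, the three binary quadratic forms $\bt_0\cof(s_1\alpha_1+s_2\alpha_2)$ have no common zero. Choose two coprime integer linear combinations of them, and let $\cR(\bt)$ be the resultant of the same combinations with $\bt$ in place of $\bt_0$. If $p\nmid\cR(\bt)$, B\'ezout's theorem allows at most four solutions for each $s_3$. For any $p\nmid\det\alpha_1$, the coefficient $\bt\cof\alpha_1$ of $s_1^2$ is non-zero modulo $p$, so there are at most $2p^2$ solutions. The remaining primes are bounded.
\end{proof}

Let $\bl$ be a special line. Then $\x_{\bl}\cdot\bQ(\y)$ is a non-zero integer multiple of $(\bl\cdot\y)(\bl'\cdot\y)$, with $\bl'$ primitive, and $\bl'\alpha\bl^T=0$ for all $\alpha\in U$. By Lemma~\ref{l:net}(ii), $\bl$ is proportional to a non-zero vector $\bl'\alpha_i\times\bl'\alpha_j$. Hence $|\bl|\ll|\bl'|^2$ and $|\x_{\bl}|\gg|\bl||\bl'|\gg|\bl|^{3/2}$. Also $\dim\bl U=2$, so there are $O(H^2)$ special lines with $|\bl|\le H$. It follows that
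\begin{equation}\label{eq:special}
\sum_{\bl\text{ special},\ |\bl|>H}\frac1{|\bl||\x_{\bl}|}\ll H^{-1/2}\qquad(H\ge1/2).
\end{equation}

\subsection*{Short vectors}
We use the following bound of Browning and Heath-Brown \cite[Thm.~6]{BHB}. Suppose that a ternary quadratic form has an integer matrix of determinant $\Delta\ne0$, whose $2\times2$ minors have greatest common divisor $D$. Then its number of primitive zeros of norm at most $T$ is
\begin{equation}\label{eq:conic}
\ll_\ve|\Delta|^\ve\big(1+TD^{1/2}|\Delta|^{-1/3}\big).
\end{equation}

\begin{lemma}\label{l:short}
Let $T\ge1$ and $H\ge1/2$. Let $\mathcal T$ be a set of primitive vectors of norm at most $T$, none of which lies on a special line with $|\bl|\le H$. Then
\[
\sum_{\bt\in\mathcal T}\frac1{\lambda(\bt)}\ll T^{1/2+\ve}(\#\mathcal T)^{1/2}+T^2H^{-1/2}.
\]
In particular, $\sum_{|\bt|\le T}\lambda(\bt)^{-1}\ll T^{2+\ve}$.
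\end{lemma}

\begin{proof}
Let $\Delta(\x)$ and $D(\x)$ be the above invariants of $\sum x_iA_i$. We first claim that
\begin{equation}\label{eq:Dsum}
\sum_{|\x|\le R,\ \Delta(\x)\ne0}D(\x)^{1/2}|\Delta(\x)|^{-1/3}\ll R^{2+\ve}\qquad(R\ge1).
\end{equation}
Each term is at most $1$, since $D^3\mid\Delta^2$. The net contains at most three double lines. Indeed, three distinct double lines span the net; they are then not concurrent, and the net is diagonal in suitable coordinates. Hence there are two coprime integer linear combinations $f_1,f_2$ of the minors. After a unimodular substitution we may assume that $x_1^2$ occurs in $f_1$ and that $x_1^3$ occurs in $\Delta$. The resultant of $f_1,f_2$ with respect to $x_1$ is divisible by $D(\x)$. It vanishes for $O(R)$ pairs $(x_2,x_3)$, which contribute $O(R^2)$.

For any other pair there are $O(R^\ve)$ possible values $d$ of $D(\x)$. The roots of a monic quadratic modulo $p^j$ lie in at most two classes modulo $p^{\lceil j/2\rceil}$. So the condition $d\mid f_1(\x)$ confines $x_1$ to $O(R^\ve)$ progressions with difference $\gg d^{1/2}$. We have $|\Delta(\x)|\gg\min_j|x_1-\rho_j|^3$, where the $\rho_j$ are the complex roots of $\Delta(\cdot,x_2,x_3)$. Each progression therefore contributes $\ll\sum_j\sum_{x_1}\min(1,d^{1/2}/|x_1-\rho_j|)\ll\log2R$. This proves \eqref{eq:Dsum}.

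For $\bt\in\mathcal T$, choose a shortest vector $\x\in\Lambda(\bt)$. If $\x\cdot\bQ$ factors over $\QQ$, then $\bt$ lies on a special line with $\x=\pm\x_{\bl}$ and $H<|\bl|\ll T$. These $\bt$ contribute $O(T^2H^{-1/2})$, by \eqref{eq:line} and \eqref{eq:special}. Any other singular conic has a single rational point. Thus, by \eqref{eq:conic} and \eqref{eq:Dsum}, only $O(R^2T^{1+\ve})$ of the remaining $\bt$ have $\lambda(\bt)\le R$, for any $R\ll T$. Dyadic summation bounds their contribution by $O(RT^{1+\ve}+\#\mathcal T/R)$, and we take $R=(\#\mathcal T/T)^{1/2}$.
\end{proof}

\section{The main term}

\begin{proposition}\label{p:M}
We have $M(B)=\fS\sigma_\infty B^3\log B+b^*B^3+O(B^{5/2+\ve})$.
\end{proposition}

\begin{proof}
Let $\varrho$ be one of finitely many periodic functions on $\ZZ^3$, and let $\bar\varrho$ be the mean value of $\varrho(\bt)\1_{\gcd(\bt)=1}$. Suppose that $f\ll1$ has Lipschitz constant $O(1/T)$ on a shell $T<|\bt|\le T'$, where $T'\le2T$. M\"obius inversion shows that the sum of $\varrho f$ over the primitive vectors in the shell is
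\begin{equation}\label{eq:shell}
\bar\varrho\int f+O(T^2).
\end{equation}
Writing $q_0(\bt)=\gcd(q(\bt),C(\bt))$, we deduce that there is a constant $b_1$ such that
\[
\sum_{|\bt|\le T}\frac{q_0(\bt)}{|\bt|^3}\int_0^\infty I\Big(r,\frac\bt{|\bt|}\Big)dr=\fS\sigma_\infty\log T+b_1+O(T^{-1}).
\]
Let $\fS_h$ be the value of $\bar\varrho$ for $\varrho(\bt)=q(\bt)\1_{q(\bt)\mid hC(\bt)}$. The divisibility condition says that $q(\bt)/q_0(\bt)$ divides $h$. Hence $\fS_h$ is periodic with mean $\fS$, and there is a constant $b_2$ such that
\[
\sum_{h<x}\frac{\fS_h}h=\fS\log x+b_2+O(x^{-1+\ve})\qquad(x>0).
\]

When $|\bt|\le B^{1/2}$ we sum over $h$ first. The result is $q_0(\bt)B^3|\bt|^{-3}\int_0^\infty I\,dr+O(B^2|\bt|^{-2})$, so this range contributes $B^3(\frac12\fS\sigma_\infty\log B+b_1)+O(B^{5/2})$. When $|\bt|>B^{1/2}$ we have $h\ll B^{1/2}$, and we apply \eqref{eq:shell} in dyadic shells for each $h$. This range contributes
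\[
B^3\int_{S^2}\int_0^\infty I(r,\bu)\sum_{h<rB^{1/2}}\frac{\fS_h}h\,dr\,d\bu+O(B^{5/2}\log B).
\]
The proposition follows, with
\begin{equation}\label{eq:bstar}
b^*=b_1+b_2\sigma_\infty+\fS\int_{S^2}\int_0^\infty I(r,\bu)\log r\,dr\,d\bu.\qedhere
\end{equation}
\end{proof}

\section{The treatment of \texorpdfstring{$E_1(B)$ and $E_2(B)$}{E1(B) and E2(B)}}

\begin{proposition}\label{p:E12}
We have $E_1(B)\ll B^{3+\ve}/Y$ and
\[
E_2(B)=B^3\sum_{\Pi\ \mathrm{special}}m(\Pi)+O(B^3/Y),
\]
the series being absolutely convergent.
\end{proposition}

\begin{proof}
By \eqref{eq:nu} and Lemma~\ref{l:short},
\[
E_1(B)\ll\sum_{|\bt|\le2B/Y}\frac{B^2}{|\bt|\lambda(\bt)}\ll\frac{B^{3+\ve}}Y.
\]

Projecting onto $\y$ shows that $\det(\Pi_{\bl}\cap\ZZ^6)\ge|\bl||\x_{\bl}|$. By \eqref{eq:special} the series converges absolutely, and the terms with $|\bl|>V^4$ sum to $O(V^{-2})$. On each of the other special planes, the weighted number of integer points is $B^3m(\Pi)+O(V^{O(1)}B^2)$. This deals with the last sum in $E_2(B)$.

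Only $O(V^8B^2)$ vectors $\y=h\bt\ll B$ have $\bt\in\cS$, so the terms $\chi\nu^*$ in $E_2(B)$ contribute $O(V^{O(1)}B^2)$. Moreover, $O(B^3/Y^2)$ vectors $\y\ll B$ have $|\bt|\le2B/Y$. Thus the second sum in $E_2(B)$, which vanishes unless $\vartheta=0$, counts the points on $\x=\bL(\y)$ with an acceptable error.

Finally, consider a solution $(\x,\y)\ll B$ with $\bt\in\cS$ and $|\bt|>B/Y$. Two special lines of norm at most $V^4$ meet in a point of norm at most $V^8$, so $\bt$ lies on just one such line $\bl$. Clearing denominators in $\x-\bL_{\bl}(\y)$ gives a vector of $\Lambda(\bt)$ of length $\ll V^{O(1)}B$. It must be parallel to $\x_{\bl}\in\Lambda(\bt)$, because $\det\Lambda(\bt)\gg B^2/Y^2$ and $\eta_1$ is small. Hence $(\x,\y)\in\Pi_{\bl}$. Conversely, by \eqref{eq:line}, the integer points on $\Pi_{\bl}$ of size $O(B)$ with $\y=\0$ or $|\bt|\le2B/Y$ number
\[
\ll\frac B{|\x_{\bl}|}\Big(B+\frac{B^2}{Y|\bl|}\Big).
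\]
The sum of this over $|\bl|\le V^4$ is $O(B^3/Y)$, by \eqref{eq:special}.
\end{proof}

\section{Application of the polynomial method}

Let $G=\Sp_6(\RR)$ act on the right of $\RR^3\times\RR^3$, preserving the form $((\ba,\m),(\bc,\n))\mapsto\ba\cdot\n-\bc\cdot\m$. Note that $\dim G=21$ and $\|g^{-1}\|=\|g\|$. Let $\Gamma=\Sp_6(\ZZ)$, with principal congruence subgroups $\Gamma(N)$. For symmetric $\alpha$ and $T>0$, put
\[
u(\alpha)=\begin{pmatrix}I&\alpha\\0&I\end{pmatrix},\qquad a_T=\begin{pmatrix}T^{-1/2}I&0\\0&T^{1/2}I\end{pmatrix},
\]
so that $a_Tu(\alpha)=u(\alpha/T)a_T$. We normalise the measure on $U$ so that $\TT=U/U_\ZZ$ has volume $1$. For $\Phi:G\to\RR$, let $\|\Phi\|_{\mathrm{Lip}}$ be the sum of $\sup|\Phi|$ and the Lipschitz constant of $\Phi$ for a fixed left-invariant Riemannian metric. This section is devoted to the following result.

\begin{proposition}\label{p:equi}
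There is an absolute constant $c>0$ such that, for any $N\ge1$ and any function $\Phi$ on $\Gamma(N)\backslash G$ with Haar mean $\overline\Phi$,
\[
\frac1{N^3}\int_{U/NU_\ZZ}\Phi(u(\alpha)a_B)\,d\alpha=\overline\Phi+O\big(N\|\Phi\|_{\mathrm{Lip}}B^{-c}\big).
\]
\end{proposition}

\subsection*{First steps}
Let $\lambda_i(g)$ be the successive minima of $\ZZ^6g$. Given $T\ge1$, reduction theory provides a measurable factorisation
\begin{equation}\label{eq:factor}
u(\alpha)a_T=\gamma(\alpha)g(\alpha),\qquad\gamma(\alpha)\in\Gamma,\quad\|g(\alpha)\|\ll\lambda_1(u(\alpha)a_T)^{-1},
\end{equation}
for $\alpha\in U$. We take $g(\alpha)$ to be $U_\ZZ$-periodic.

\begin{lemma}\label{l:nondiv}
For $R\ge1$ we have $\meas\{\alpha\in\TT:\|g(\alpha)\|>R\}\ll R^{-4}$.
\end{lemma}

\begin{proof}
If $\lambda_1(u(\alpha)a_T)\le\eta<1$, there is an integer vector with $0<|\ba|\le\eta T^{1/2}$ such that $\ba\alpha$ is within $\eta T^{-1/2}$ of $\ZZ^3$. For given $\ba$, this happens on a set of measure $O((\eta T^{-1/2})^r)$, where $r=\dim\ba U$. By Lemma~\ref{l:net}(ii) we have $r\in\{2,3\}$, and $O((\eta T^{1/2})^r)$ vectors $\ba$ have a given value of $r$. The total measure is $O(\eta^4)$.
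\end{proof}

\subsection*{Escape from subvarieties}
The degree of a closed subset of $\Sp_6(\CC)\subset\CC^{36}$ will mean the sum of the degrees of its components.

\begin{lemma}\label{l:zero}
There is an absolute constant $c>0$ such that
\[
\meas\{\alpha\in\TT:\gamma(\alpha)\in\cZ\}\ll(\deg\cZ)\,T^{-c}
\]
for every proper Zariski closed set $\cZ\subset\Sp_6(\CC)$ that is stable under left multiplication by $u(U_\CC)$.
\end{lemma}

\begin{proof}
We argue by induction on $\dim\cZ$, starting from the empty set and decreasing $c$ at each step. The components of $\cZ$ are stable under the connected group $u(U_\CC)$, so we may take $\cZ$ irreducible. Let $R=T^{c'}$ and $R_0=R^{c''}$, for small absolute constants $c',c''>0$. We may assume that $T$ is large and that $\deg\cZ\le R$.

Let $\cZ'$ be the union of the sets $\cZ\cap\cZ\rho^{-1}$, over all $\rho\in\Sp_6(\QQ)$ with $\cZ\rho\ne\cZ$ whose norm and denominator are at most $2R$. Then $\dim\cZ'<\dim\cZ$, and $\deg\cZ'\le R^{O(1)}$ by B\'ezout's inequality. If $c'$ is small enough, the induction hypothesis shows that $\gamma(\alpha)\in\cZ'$ on a set of measure $O(1/R)$. In view of Lemma~\ref{l:nondiv}, it remains to bound the measure of
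\[
\mathcal A=\{\alpha\in\TT:\gamma(\alpha)\in\cZ\setminus\cZ',\ \|g(\alpha)\|\le R_0\}.
\]
Fix a set $\mathcal P$ of $\lceil(\log T)^2\rceil$ primes in $(R,2R]$. We suppose that $\meas\mathcal A>3\#\mathcal P/R$ and derive a contradiction.

\medskip\noindent{\em Elements of the stabiliser.}
Let $\alpha_1,\alpha_2,\alpha_3$ be a basis of $U_\ZZ$. For $p\in\mathcal P$ and $1\le i\le3$, consider the points of $\mathcal A$ whose coset modulo $\ZZ\alpha_i/p$ contains no other point of $\mathcal A$. They form a set with $p$ disjoint translates, which thus has measure at most $1/p$. Hence there is an $\alpha\in\mathcal A$ such that, for every $p$ and $i$, some point $\alpha'=\alpha+b\alpha_i/p$ with $p\nmid b$ lies in $\mathcal A$. We represent $\alpha$ by a bounded element of $U$ and write $\gamma=\gamma(\alpha)$, so that $\|\gamma\|\ll T$. By \eqref{eq:factor}, the matrix $\rho=\rho_{p,i}=g(\alpha)g(\alpha')^{-1}$ satisfies
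\begin{equation}\label{eq:rho}
\gamma\rho=u(-b\alpha_i/p)\gamma(\alpha').
\end{equation}
So $\rho$ is rational with denominator exactly $p$, and $\|\rho\|\le R_0^2$. Since $\gamma\rho\in\cZ$ and $\gamma\in\cZ\setminus\cZ'$, we have $\cZ\rho=\cZ$. Let $\mathbf H$ be the Zariski closure of the group generated by the $\rho_{p,i}$. It stabilises $\cZ$, and so $\mathbf H\ne\Sp_6$. It is infinite, because the $\rho_{p,1}$ are distinct and finite subgroups of $\mathrm{GL}_6(\QQ)$ have bounded order.

\medskip\noindent{\em An invariant vector.}
Let $\mathfrak g=\mathfrak{sp}_6(\QQ)$, and let $\mathcal E\subset\End\mathfrak g$ be the algebra with identity generated by the $\Ad\rho_{p,i}$. It is spanned by words of length at most $441$. The group acts on $\End\mathfrak g$ by left multiplication through $\Ad$, and hence on $\bigwedge^j\End\mathfrak g$, where $j=\dim\mathcal E$. We use the integral structure coming from $\mathfrak g\cap M_6(\ZZ)$, with a basis on which $a_T$ acts by integral powers of $T$. The line $\bigwedge^j\mathcal E$ is spanned by a primitive integer vector $v$ with $|v|\le R^{O(1)}$.

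This is an eigenvector of $\rho=\rho_{p,i}$. The eigenvalue is a unit of $\ZZ[1/p]$, and both it and its inverse are $\ll R_0^{O(1)}$. If $c''$ is small enough, it follows that $\rho v=\pm v$. Put $v'=\gamma v$. Then \eqref{eq:rho} shows that $u(b\alpha_i/p)v'=\pm\gamma(\alpha')v$ is integral. Now each coordinate of $u(s\alpha_i)v'$ is a polynomial in $s$ with integer coefficients of size $T^{O(1)}$. If it were not constant, its leading coefficient would be divisible by every $p\in\mathcal P$, which is impossible. Thus $v'$ is fixed by $u(U)$.

For an invertible symmetric matrix $S$, let $H_S\subset G$ be the copy of $\mathrm{SL}_2(\RR)$ formed by the matrices $\left(\begin{smallmatrix}s_1I&s_2S\\s_3S^{-1}&s_4I\end{smallmatrix}\right)$ with $s_1s_4-s_2s_3=1$. Take $S\in U$, as we may by Lemma~\ref{l:net}(i). Then $v'$ is a sum of highest weight vectors for $H_S$, so $a_T^{-1}$ multiplies each non-zero coordinate of $v'$ by a non-negative power of $T$. But these coordinates are integers, and
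\[
|a_T^{-1}v'|=|a_T^{-1}u(-\alpha)\gamma v|=|g(\alpha)^{-1}v|\le R^{O(1)}<T.
\]
Hence $v'$ has weight zero, and so it is fixed by $H_S$ for every invertible $S\in U$. By Lemma~\ref{l:net}(i) the matrices $S^{-1}$ span all symmetric matrices. Thus $v'$ is fixed by the whole lower unipotent radical. Having weight zero, it is then fixed by every $H_S$, and these groups generate $G$.

We conclude that $v$ is fixed by $G$, whence $\mathcal E$ contains $\Ad\Sp_6(\QQ)$. The Lie algebra of $\mathbf H$ is stable under $\mathcal E$, so it is a proper non-zero ideal of the simple Lie algebra $\mathfrak g$. This is the desired contradiction.
\end{proof}

\subsection*{Hecke operators}
We need the following case of a theorem of Oh \cite[Thm.~1.1]{Oh}. In a unitary representation of $\Sp_6(\QQ_p)$ with no non-zero invariant vector, let $v$ be a unit vector fixed by $\Sp_6(\ZZ_p)$. Then
\begin{equation}\label{eq:Oh}
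\langle gv,v\rangle\ll p^{-1/2}\qquad(g\notin\Sp_6(\ZZ_p)),
\end{equation}
with an absolute implied constant.

\begin{proof}[Proof of Proposition~\ref{p:equi}]
Let $K$ be a small absolute power of $B$, and put $T=B/K$ and $R=K^{1/500}$. We may assume that $\overline\Phi=0$, $\|\Phi\|_{\mathrm{Lip}}\le1$ and $N\le R$. For a prime $p\in(K,2K]$, define
\[
\Psi_p(g)=p^{-3}\sum_{\beta\in U_\ZZ/pU_\ZZ}\Phi(a_pu(N\beta)g).
\]
This is a function on $\Gamma(Np)\backslash G$ with $\|\Psi_p\|_{\mathrm{Lip}}\le1$. Since $a_pu(\alpha)a_{B/p}=u(\alpha/p)a_B$, the average that we must bound is equal to
\begin{equation}\label{eq:hecke}
\frac1{N^3}\int_{U/NU_\ZZ}\Psi_p\big(\gamma(\alpha)g(\alpha)a_{K/p}\big)\,d\alpha,
\end{equation}
for each $p$.

The Haar mean of $\Psi_p^2$ is the average over $\beta$ of the means of $\Phi(u(N\beta/p)g)\Phi(g)$. Let $\Gamma'$ be the principal congruence subgroup of level $N$ in $\Sp_6(\ZZ[1/p])$. By strong approximation, $\Phi$ may be viewed as an $\Sp_6(\ZZ_p)$-fixed vector in $L_0^2(\Gamma'\backslash(G\times\Sp_6(\QQ_p)))$, and this space has no non-zero $\Sp_6(\QQ_p)$-invariant vector. The means in question are the matrix coefficients of $\Phi$ at $u(N\beta/p)$. So, by \eqref{eq:Oh}, the mean of $\Psi_p^2$ is $O(p^{-1/2})$.

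Let $\Omega_p$ be the set of reductions modulo $p$ of those $\gamma\in\Gamma$ for which $|\Psi_p(\gamma g)|>1/R$ for some $\|g\|\le2R$. It is stable under left multiplication by $u(U_\ZZ)$, because $p\nmid N$ and $\Psi_p$ is invariant under $u(NU_\ZZ)$. Each element of $\Omega_p$ gives a ball of radius $\asymp1/R$ about a point $\gamma g$, on which $|\Psi_p|\gg1/R$. As $\Gamma$ has $O(R^{72})$ elements of norm $O(R^2)$, these balls cover any point of $\Gamma(Np)\backslash G$ at most $O(R^{72})$ times. Since $[\Gamma:\Gamma(Np)]\le(Np)^{21}$, we obtain
\[
\#\Omega_p\ll R^{23+72}(Np)^{21}p^{-1/2}\ll K^{21-1/4}.
\]

We now construct the auxiliary polynomial. Choose $21$ matrix entries that are algebraically independent on $\Sp_6$, and let $D=\lceil K^{87/88}\rceil$. By the pigeonhole principle there is a non-zero integer polynomial $f$ in these entries, of degree less than $D$ in each, that vanishes modulo $p$ on $\Omega_p$ for all primes $p\in(K,2K]$, and whose coefficients have modulus at most
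\[
\exp\Big(D^{-21}\sum_p\#\Omega_p\log p\Big)=\exp(O(D)).
\]
Let $\cZ$ be the set of $\gamma\in\Sp_6(\CC)$ such that $f(u(\beta)\gamma)=0$ for all $\beta\in U_\CC$. It satisfies the hypotheses of Lemma~\ref{l:zero}, and $\deg\cZ\le K^{O(1)}$ by B\'ezout's inequality. Suppose that $\gamma\in\Gamma\setminus\cZ$ and $\|\gamma\|\le B$. Then $f(u(\beta)\gamma)\ne0$ for some $\beta\in U_\ZZ$ of size $O(D)$. This integer has size $\exp(O(D\log B))$, and it is divisible by every $p$ for which $\gamma\in\Omega_p$. Hence such primes make up a proportion $O(K^{-1/88}\log B)$ of those in $(K,2K]$.

Finally we average \eqref{eq:hecke} over $p$, taking $\alpha\ll N$. Lemmas~\ref{l:nondiv} and~\ref{l:zero} allow us to discard those $\alpha$ with $\|g(\alpha)\|>R$ or $\gamma(\alpha)\in\cZ$. For the others, $\|\gamma(\alpha)\|\le B$, and the integrand is at most $1/R$ in modulus unless $\gamma(\alpha)\in\Omega_p$. We obtain the bound $O(R^{-1}+K^{O(1)}T^{-c}+K^{-1/88}\log B)$, with $c$ as in Lemma~\ref{l:zero}. This suffices.
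\end{proof}

\section{The treatment of \texorpdfstring{$E_3(B)$}{E3(B)}}

It remains to establish the following estimate.

\begin{proposition}\label{p:E3}
We have $E_3(B)\ll B^{3+\ve}/Y$.
\end{proposition}

The idea is that the shift by $\z$ in $\nu_\z$ corresponds to a right translation on $\Gamma(N)\backslash G$. By Proposition~\ref{p:equi}, it therefore has little effect on the sum over $\bt$. On the other hand, averaging over $\z$ turns $\nu_\z$ into $\nu^*$.

\subsection*{Building blocks}
A decomposable bivector $\pi=(\ba,\m)\wedge(\bc,\n)\in\bigwedge^2\RR^6$ has Pl\"ucker coordinates
\[
\bt=\ba\times\bc,\qquad P=\ba^T\n-\bc^T\m,\qquad\bs=\m\times\n.
\]
The quantity $k=\tr P$ is $G$-invariant. Let $[\bt]=\ba^T\bc-\bc^T\ba$, which is the alternating matrix formed from the coordinates of $\bt$. Then $a_B$ sends $(\bt,P,\bs)$ to $(\bt/B,P,B\bs)$, while $u(\sigma)$ sends it to
\begin{equation}\label{eq:action}
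\big(\bt,\ P+[\bt]\sigma,\ \bs+\m\times\bc\sigma+\ba\sigma\times\n+\bt\cof\sigma\big).
\end{equation}

If $\bt\ne\0$, then $\m=\ba\Theta$ and $\n=\bc\Theta$ for a matrix $\Theta$, which is unique modulo $\bt^T\RR^3$. The plane of $\pi$ is the graph of $\Theta$ over $\bt^\perp$. We have $P=[\bt]\Theta$ and $k=\bw(\Theta)\cdot\bt$, where
\[
\bw(\Theta)=(\Theta_{32}-\Theta_{23},\ \Theta_{13}-\Theta_{31},\ \Theta_{21}-\Theta_{12}).
\]
Define
\[
\br=\bw(\Theta)\cof A(\bt)-\xi(\Theta)\times\bQ(\bt).
\]
If $\Theta=\bt^T\bu$, then $\bw(\Theta)=\bu\times\bt$ and $\xi(\Theta)=\bu A(\bt)$, so that $\br=\0$. Thus $r_i=\tr(R_i(\bt)\Theta)$, for a matrix $R_i$ of integral quadratic forms satisfying $R_i(\bt)\bt^T=0$. The syzygies of $t_1,t_2,t_3$ over $\ZZ[\bt]$ are generated by the rows of $[\bt]$, so $R_i=R_i'[\bt]$ with $R_i'$ linear. Hence $\br=\br(\pi)$ is \emph{bilinear in $\bt$ and $P$, with integer coefficients}, and we use this expression to define it on all of $\bigwedge^2\RR^6$. For decomposable $\pi$ and symmetric $\sigma$, the definition gives
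\begin{equation}\label{eq:r}
\br\cdot\bQ(\bt)=kJ(\bt),\qquad\br(\pi u(\sigma))=\br(\pi)-\xi(\sigma)\times\bQ(\bt).
\end{equation}
In particular, $\bt$, $\br$ and $k$ are invariant under $u(U)$.

Let $\mathcal G$ be the set of decomposable integer bivectors with $\bt\ne\0$. Each is the exterior product of two integer vectors. If $\bt\neq\0$ and $[\bt]\alpha=0$, then $\alpha$ has rank at most one. So $\alpha\mapsto[\bt]\alpha$ is injective on $U$, and $U_\ZZ$ acts freely on $\mathcal G$. By compactness,
\begin{equation}\label{eq:inj}
|[\bt]\alpha|\asymp|\bt||\alpha|\qquad(\alpha\in U).
\end{equation}
Let $\Xi\subset\ZZ^3$ be the image under $\xi$ of the symmetric integer matrices. Replacing $N_1$ by a multiple, we assume that $N_1\ZZ^3\subset\Xi$ and that $N_1\bL$ and $N_1\vartheta$ are integral. For $\bt\in\ZZ^3$, let $n(\bt)$ be the largest $n\mid N_1$ such that $\bQ(\bt)\in n\Xi$. This is a periodic function of $\bt$.

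\begin{lemma}\label{l:param}
\begin{enumerate}
\item[(i)] For real $\bt\ne\0$, the map $\Theta\mapsto(\br,k)$ has kernel $U\oplus\bt^T\RR^3$.
\item[(ii)] For primitive $\bt$, each $(\br,k)\in N_1^2\ZZ^4$ with $\br\cdot\bQ(\bt)=kJ(\bt)$ arises from exactly $n(\bt)$ orbits in $\mathcal G/U_\ZZ$.
\item[(iii)] Let $\bt=d\bt'$, with $\bt'$ primitive and $d\ge1$, and put $e=\kappa(d)$. Then any triple $(\bt,\br,k)$ arises from $O(d^{3+\ve}e^{-2}\gcd(e,\cR(\bt')))$ orbits.
\end{enumerate}
\end{lemma}

\begin{proof}
(i): If $k=0$, we can make $\Theta$ symmetric by subtracting some $\bt^T\bu$. If also $\br=\0$, then $\xi(\Theta)$ is a multiple of $\bQ(\bt)=\xi(\bt^T\bt)$, and so $\Theta\in U+\RR\bt^T\bt$.

(ii): The elements of $\mathcal G$ above $\bt$ correspond to $\Theta\in M_3(\ZZ)/\bt^T\ZZ^3$. Those with $k=0$ are represented by symmetric integer matrices, uniquely modulo $\ZZ\bt^T\bt$. So the kernel of $\Theta\mapsto(\br,k)$, taken modulo $U_\ZZ$, is $(\Xi\cap\QQ\bQ(\bt))/\ZZ\bQ(\bt)$, which has order $n(\bt)$. The image contains $N_1^2\Lambda(\bt)\times\{0\}$, since the cross products of $\bQ(\bt)$ with integer vectors fill out $q(\bt)\Lambda(\bt)$. It also contains an element with $k=1$. Hence it contains $N_1^2$ times any integer solution.

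(iii): Fix $\pi\in\mathcal G$ with the given invariants. By (i), any other is $\pi u(\alpha)$ with $\alpha\in U$. By \eqref{eq:action}, the matrix $[\bt']d\alpha$ is integral. On extending a basis of $\bt'^\perp\cap\ZZ^3$ to one of $\ZZ^3$, we see that $d\alpha$ differs from a symmetric integer matrix by $s\bt'^T\bt'$, for some $s\in\RR$. Applying $\xi$ gives $s\bQ(\bt')\in\ZZ^3$, whence $N_1s\in\ZZ$. Thus $\alpha=\beta/(N_1d)$, where $\beta\in U_\ZZ$ only matters modulo $N_1d$. The last component of \eqref{eq:action} now requires that
\[
\bt'\cof\beta+N_1(\m\times\bc\beta+\ba\beta\times\n)\equiv\0\bmod d.
\]
We conclude by applying Lemma~\ref{l:net}(iii) to each prime $p\mid d$.
\end{proof}

\subsection*{Uniform upper bounds}
Write $g_\alpha=u(\alpha)a_B$, and let $\mathcal G_\rho(\alpha)=\{\pi\in\mathcal G:|\pi g_\alpha|\le\rho\}$.

\begin{lemma}\label{l:moment}
\begin{enumerate}
\item[(i)] If $\rho\le1/2$, then $\int_\TT\#\mathcal G_\rho(\alpha)\,d\alpha\ll B^\ve\rho^3$. The bivectors with $\br\ne\0$ contribute $O(B^\ve\rho^4)$.
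\item[(ii)] If $1\le\rho\le B$ and $D\ge1$, then the bivectors with $\cR(\bt)\ne0$ and $\kappa(\gcd(\bt))>D$ contribute $O(B^\ve\rho^6/D)$ to the same integral.
\end{enumerate}
\end{lemma}

\begin{proof}
By unfolding, each orbit contributes $\meas\{\alpha\in U:|\pi g_\alpha|\le\rho\}$. This is $O(\rho^3|\bt|^{-3})$, by \eqref{eq:action} and \eqref{eq:inj}. Write $\bt=d\bt'$ as above. By bilinearity, $\br=d\br'$, where $\br'\in\ZZ^3$ and $\br'\cdot\bQ(\bt')=kJ(\bt')$. If the orbit contributes at all, then $d|\bt'|\le B^2$, $\br'\ll\rho|\bt'|$ and $k\ll\rho$. Let $N(\bt')$ be the number of such pairs $(\br',k)$. Lemma~\ref{l:param}(iii) bounds the integral by
\[
\ll B^\ve\rho^3\sum_{|\bt'|\le B^2}\frac{N(\bt')}{|\bt'|^3}\sum_{e\le B^2}\frac{\gcd(e,\cR(\bt'))}{e^2}.
\]
The inner sum is $O(B^\ve)$. If $\cR(\bt')\ne0$ and we restrict to $e>D$, it is $O(B^\ve/D)$ by the divisor bound. In case (i) we have $k=0$, and \eqref{eq:lattice} allows $O(\rho|\bt'|/\lambda(\bt'))$ non-zero vectors $\br'$. In case (ii) it gives $N(\bt')\ll\rho^3|\bt'|/\lambda(\bt')$. Finally, $\sum|\bt'|^{-3}\ll B^\ve$, and $\sum|\bt'|^{-2}\lambda(\bt')^{-1}\ll B^\ve$ by Lemma~\ref{l:short}.
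\end{proof}

The next result shows that few non-trivial solutions are lost in the cusp.

\begin{lemma}\label{l:cusp}
Let $\rho$ be sufficiently large and let $\eta\le\rho^{-2}$. Let $\mathcal N(\alpha)$ be the number of pairs $\bv,\bv'\in\ZZ^6$ with $|\bv g_\alpha|,|\bv'g_\alpha|\le\rho$, such that $(\br,k)\ne(\0,0)$ for $\bv\wedge\bv'$. Then
\[
\int_{\{\alpha\in\TT:\lambda_1(g_\alpha)\le\eta\}}\mathcal N(\alpha)\,d\alpha\ll B^\ve\rho^{12}\eta^{1/4}.
\]
\end{lemma}

\begin{proof}
The lattice $\ZZ^6g_\alpha$ is isometric to its dual, so $\lambda_3\ll1\ll\lambda_4$ and $\mathcal N(\alpha)\ll\rho^{12}(\lambda_1\lambda_2\lambda_3)^{-2}$. Since $\lambda_1\ge B^{-1/2}$, we may confine $\lambda_1,\lambda_2,\lambda_3$ to dyadic intervals. Choose independent $\bv_1,\bv_2,\bv_3\in\ZZ^6$ with $|\bv_ig_\alpha|=\lambda_i$. Note that a non-zero decomposable integer bivector with $|\pi g_\alpha|<1$ lies in $\mathcal G$. Indeed, $\bt=\0$ would force $P=0$, and then $\bs=\0$.

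Suppose first that $\lambda_3>\lambda_1^{3/4}$. We apply Lemma~\ref{l:moment}(i) to $\bv_1\wedge\bv_2$ and find that the set of relevant $\alpha$ has measure $O(B^\ve(\lambda_1\lambda_2)^3)$. This suffices, since $\lambda_1\lambda_2\lambda_3^{-2}\le\lambda_1/\lambda_3\le\eta^{1/4}$.

Suppose next that $\lambda_3\le\lambda_1^{3/4}$ and $\mathcal N(\alpha)\ne0$. Then $\rho\lambda_3<1$. As the symplectic form is integral, $\bv_1,\bv_2,\bv_3$ span a Lagrangian subspace $\mathcal L$, which contains every $\bv\in\ZZ^6$ with $|\bv g_\alpha|\le\rho$. Now $k$ vanishes on $\bigwedge^2\mathcal L$, so the quadratic map $\br$ does not. Hence $\br(\pi)\ne\0$, where $\pi$ is one of the $\bv_i\wedge\bv_j$ or a sum of two of them. This $\pi$ is decomposable, because $\dim\mathcal L=3$, and $|\pi g_\alpha|\le2\lambda_3^2$. By Lemma~\ref{l:moment}(i), such $\alpha$ have measure $O(B^\ve\lambda_3^8)$. This too suffices, since $\lambda_3^8(\lambda_1\lambda_2\lambda_3)^{-2}\le\lambda_3^6\lambda_1^{-4}\le\eta^{1/2}$.
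\end{proof}

\subsection*{Invariance under shifts}

\begin{lemma}\label{l:shift}
Let $h\le Z$ and put $\Sigma(\z)=B^{-3}\sum_{\bt\notin\cS}\chi(\bt/B)\nu_\z(h,\bt)$, the sum being over primitive $\bt$. Then $\Sigma(\z)=\Sigma(\0)+O(B^\ve/V)$ for $|\z|\le Z$.
\end{lemma}

\begin{proof}
Put $k_h=N_1^3h\vartheta$ and $\x(\pi)=N_1^{-3}\br(\pi)+h\bL(\bt)$. For integer bivectors, set
\[
\theta(\pi)=n(\bt)^{-1}\1_{\x(\pi)\in\ZZ^3}.
\]
This is invariant under $u(U_\ZZ)$ and has a period $N_0$ depending only on $F$. Below, all sums over $\pi$ are restricted to $\pi\in\mathcal G$ with $k=k_h$. Let $\bt$ be primitive. By \eqref{eq:C}, \eqref{eq:r} and Lemma~\ref{l:param}(ii), if the orbits above $\bt$ are weighted by $\theta$, then $\x(\pi)$ runs over the integer solutions of $\x\cdot\bQ(\bt)=hC(\bt)$, each with total weight $1$. The solution is trivial precisely when $(\br,k)=(\0,0)$.

For a real bivector with $\bt\ne\0$, define $\beta(\pi)\in U$ by requiring $[\bt]\beta(\pi)$ to be the orthogonal projection of $P$ onto $[\bt]U$. Then $\beta(\pi u(\alpha))=\beta(\pi)+\alpha$ for $\alpha\in U$. Fix a smooth compactly supported $\phi\ge0$ on $U$ with integral $1$, and let
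\[
\varphi(\pi)=\phi(\beta(\pi))\,W(\x(\pi),h\bt)\,\chi(\bt),
\]
with $\varphi=0$ when $\bt=\0$. Choose a symmetric matrix $\sigma\ll Z$ with $\xi(\sigma)=-N_1^3\z$. Since $g_\alpha u(\sigma)=a_Bu(\sigma)u(B\alpha)$, it follows from \eqref{eq:r} that
\[
\int_U\varphi(\pi g_\alpha u(\sigma))\,d\alpha=B^{-3}W\Big(\frac{\x(\pi)}B+\z\times\bQ\Big(\frac\bt B\Big),\frac{h\bt}B\Big)\chi\Big(\frac\bt B\Big).
\]
Consequently
\begin{equation}\label{eq:unfold}
\Sigma(\z)=\int_\TT\sum_{\substack{\pi:\ \gcd(\bt)=1\\\bt\notin\cS,\ (\br,k)\ne(\0,0)}}\theta(\pi)\varphi(\pi g_\alpha u(\sigma))\,d\alpha.
\end{equation}

Consider a real decomposable bivector with $k=k_h$ at which $\varphi\ne0$. It has $1/Z\le|\bt|\ll1$ and $\br,k,\beta\ll Z$. By Lemma~\ref{l:param}(i), the linear map $\Theta\mapsto(\br,k,\beta)$ is injective modulo $\bt^T\RR^3$. By compactness and homogeneity in $\bt$, we may therefore take $\Theta\ll Z^{O(1)}$. So, if $\eta_2$ is small enough, then $\|u(\sigma)\|\le V$ and
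\begin{equation}\label{eq:support}
|\pi g|\le V\quad\text{whenever }g\in G\text{ and }\varphi(\pi gu(\sigma))\ne0,
\end{equation}
for every $\pi$ in our sums. The same holds with $\sigma=0$.

\medskip\noindent{\em Removing the cusp.}
Let $\omega(g)=\min(1,\max(0,V^{151}\lambda_1(g)-1))$. We claim that inserting the factor $\omega(g_\alpha u(\sigma))$ into \eqref{eq:unfold} changes it by $O(B^\ve/V)$.

Call $\bt$ \emph{skew} if it is orthogonal to a non-zero integer vector of norm at most $B^{1/2}/V^2$. By \eqref{eq:line}, there are $O(B^3/V^4)$ skew primitive vectors $\bt\ll B$. With $|W|$ in place of $W$, \eqref{eq:lattice} gives $\nu_\z(h,\bt)\ll ZB/\lambda(\bt)$ when $\chi(\bt/B)\ne0$. By Lemma~\ref{l:short} with $H=V^4$, the skew $\bt\notin\cS$ therefore contribute $O(B^\ve Z/V^2)$, with or without the new factor.

If $\bt$ is not skew and $|\pi g_\alpha|\le V$, then the integer points in the plane of $\pi$ are sent by $g_\alpha$ to a lattice with determinant at most $V$ and first minimum at least $V^{-2}$. Thus $\pi=\bv\wedge\bv'$, with $|\bv g_\alpha|,|\bv'g_\alpha|\le2V^3$. Moreover $\omega(g_\alpha u(\sigma))=1$ unless $\lambda_1(g_\alpha)\le2V^{-150}$. Lemma~\ref{l:cusp} bounds the change by $O(B^\ve V^{36-150/4})$, which proves the claim.

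\medskip\noindent{\em Removing the side conditions.}
Consider the $u(U_\CC)$-invariant polynomial
\[
f(\pi)=r_1(\pi)\,\cR(\bt)\prod_{\bl\text{ special},\ |\bl|\le V^4}(\bl\cdot\bt),
\]
of degree $O(V^8)$. It does not vanish identically on the $G$-orbit of any non-zero decomposable bivector. Indeed, some Lagrangian meets the associated plane trivially, so the orbit contains a point with $\bt\ne\0$. The block diagonal subgroup $\mathrm{GL}_3(\RR)$ moves $\bt$ into general position, after which \eqref{eq:r} lets us make $r_1\ne0$.

We use \eqref{eq:factor} with $T=B$. If $\omega(g_\alpha u(\sigma))\ne0$, then $\|g(\alpha)\|\ll V^{152}$. For $\pi\in\mathcal G_V(\alpha)$, the integer bivector $\pi_0=\pi\gamma(\alpha)$ then has norm at most $V^{O(1)}$. Applying Lemma~\ref{l:zero} to each of the hypersurfaces $\{\gamma:f(\pi_0\gamma^{-1})=0\}$, we get
\begin{equation}\label{eq:fzero}
\int_\TT\omega(g_\alpha u(\sigma))\,\#\{\pi\in\mathcal G_V(\alpha):f(\pi)=0\}\,d\alpha\ll V^{O(1)}B^{-c}\ll1/V,
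\end{equation}
if $\eta_1$ is small enough. So we may replace the conditions $\bt\notin\cS$ and $(\br,k)\ne(\0,0)$ by the stronger condition $f(\pi)\ne0$. Next we replace $\1_{\gcd(\bt)=1}$ by $\sum_{e\mid\bt,\,e\le V^7}\mu(e)$. The difference is $O(B^\ve)$, and it vanishes unless $\kappa(\gcd(\bt))>V^7$. By Lemma~\ref{l:moment}(ii), this costs $O(B^\ve/V)$. Finally we use \eqref{eq:fzero} again to drop the condition $f(\pi)\ne0$. Altogether,
\[
\Sigma(\z)=\sum_{e\le V^7}\mu(e)\int_\TT\Phi_e(g_\alpha u(\sigma))\,d\alpha+O(B^\ve/V),\qquad
\Phi_e(g)=\omega(g)\sum_{\pi:\ e\mid\bt}\theta(\pi)\varphi(\pi g).
\]

\medskip\noindent{\em Equidistribution.}
Bivectors with $\bt=\0$ have $\varphi(\pi g_\alpha u(\sigma))=0$. We may therefore extend the sum defining $\Phi_e$ to all non-zero decomposable integer $\pi$ with $k=k_h$ and $e\mid\bt$, and \eqref{eq:support} remains valid for these. Then $\Phi_e$ is a function on $\Gamma(eN_0)\backslash G$. Near any point in the support of $\omega$, at most $V^{O(1)}$ terms are non-zero, by \eqref{eq:support}. Also, $\varphi$ has Lipschitz constant at most $V^{O(1)}$ on the ball of radius $2V$. Hence $g\mapsto\Phi_e(gu(\sigma))$ has Lipschitz norm at most $V^{O(1)}$, and its Haar mean is $\overline{\Phi_e}$. If $\eta_1$ is small enough, Proposition~\ref{p:equi} yields
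\[
\Sigma(\z)=\sum_{e\le V^7}\mu(e)\overline{\Phi_e}+O(B^\ve/V).
\]
The main term does not depend on $\z$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:E3}]
Only $B/Y\le|\bt|\ll B$ and $h\ll Y$ contribute to $E_3(B)$. Fix a smooth radial function $\psi\ge0$, supported in the unit ball of $\RR^3$ and with integral $1$. Let $\bar\nu(h,\bt)=\int\nu_{Z\z}(h,\bt)\psi(\z)\,d\z$. Lemma~\ref{l:shift} gives
\[
E_3(B)=\sum_{h\ll Y}\sum_{\bt\notin\cS}\chi(\bt/B)\big(\bar\nu(h,\bt)-\nu^*(h,\bt)\big)+O(B^{3+\ve}Y/V).
\]
Both $\bar\nu$ and $\nu^*$ vanish unless $q(\bt)\mid hC(\bt)$, as we now assume. The map $\z\mapsto BZ\z\times\bQ(\bt/B)$ pushes $\psi$ forward to a probability density $\rho^{-2}\psi_1(\cdot/\rho)$ on the plane $\bQ(\bt)^\perp$. Here $\psi_1$ is a fixed smooth radial function of compact support, and $\rho=BZ|\bQ(\bt/B)|\gg BZ/Y^2$. Hence
\[
\bar\nu(h,\bt)=\int_{\bu\cdot\bQ(\bt)=hC(\bt)}W\Big(\frac\bu B,\frac{h\bt}B\Big)\sum_\x\rho^{-2}\psi_1\Big(\frac{\bu-\x}\rho\Big)\,d\bu,
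\]
where $\x$ runs over a coset of $\Lambda(\bt)$ with at most one point removed. Since $\rho\gg\lambda(\bt)$, \eqref{eq:lattice} shows that the inner sum is $1/\det\Lambda(\bt)+O(1/(\rho\lambda(\bt)))$. Therefore
\[
\bar\nu(h,\bt)-\nu^*(h,\bt)\ll\frac{BY^2}{Z\lambda(\bt)}.
\]
By Lemma~\ref{l:short}, the sum of this over $h$ and $\bt$ is $O(B^{3+\ve}Y^3/Z)$. As $Y^4=Z\le V$, this completes the proof of the proposition, and with it that of Theorem~\ref{t:main}.
\end{proof}

\begin{thebibliography}{BMW26}

\bibitem[BBS14]{BBS} V. Blomer, J. Br\"udern and P. Salberger, On a certain senary cubic form. \emph{Proc. London Math. Soc.} \textbf{108} (2014), 911--964.

\bibitem[BBH22]{BBH} D. Bonolis, T. Browning and Z. Huang, Density of rational points on some quadric bundle threefolds. arXiv:2204.09322.

\bibitem[BG08]{BG} J. Bourgain and A. Gamburd, Uniform expansion bounds for Cayley graphs of $\mathrm{SL}_2(\mathbb F_p)$. \emph{Ann. of Math.} \textbf{167} (2008), 625--642.

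\bibitem[BHB05]{BHB} T. D. Browning and D. R. Heath-Brown, Counting rational points on hypersurfaces. \emph{J. reine angew. Math.} \textbf{584} (2005), 83--115.

\bibitem[BMW26]{BMW} T. Browning, R. Munshi and V. Y. Wang, Beyond the square-root barrier: cubic forms of Perazzo type. arXiv:2604.19045.

\bibitem[EMO05]{EMO} A. Eskin, S. Mozes and H. Oh, On uniform exponential growth for linear groups. \emph{Invent. Math.} \textbf{160} (2005), 1--30.

\bibitem[FMT89]{FMT} J. Franke, Y. I. Manin and Y. Tschinkel, Rational points of bounded height on Fano varieties. \emph{Invent. Math.} \textbf{95} (1989), 421--435.

\bibitem[GH78]{GH} P. Griffiths and J. Harris, \emph{Principles of algebraic geometry}. Wiley, 1978.

\bibitem[HBL25]{HBL} D. R. Heath-Brown and D. Loughran, Manin's conjecture for quintic del Pezzo surfaces with a conic bundle structure. arXiv:2506.02829.

\bibitem[HV09]{HV} H. A. Helfgott and A. Venkatesh, How small must ill-distributed sets be? \emph{Analytic number theory}, 224--234, Cambridge Univ. Press, 2009.

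\bibitem[LMW22]{LMW} E. Lindenstrauss, A. Mohammadi and Z. Wang, Effective equidistribution for some one parameter unipotent flows. arXiv:2211.11099.

\bibitem[Oh02]{Oh} H. Oh, Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants. \emph{Duke Math. J.} \textbf{113} (2002), 133--192.

\bibitem[Pey95]{Peyre} E. Peyre, Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano. \emph{Duke Math. J.} \textbf{79} (1995), 101--218.

\bibitem[Pre26]{Equi} \emph{Manin's conjecture for equivariant compactifications of algebraic groups and homogeneous spaces}. Preprint, arXiv:2612.37749.

\bibitem[Sha96]{Shah} N. A. Shah, Limit distributions of expanding translates of certain orbits on homogeneous spaces. \emph{Proc. Indian Acad. Sci. Math. Sci.} \textbf{106} (1996), 105--125.

\bibitem[Wal14]{Walsh} M. N. Walsh, The algebraicity of ill-distributed sets. \emph{Geom. Funct. Anal.} \textbf{24} (2014), 959--967.

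\end{thebibliography}

\end{document}
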